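\documentclass[11pt]{amsart}
\usepackage[margin=30mm]{geometry}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}{Proposition}[section]
\newtheorem{lem}{Lemma}[section]
\newtheorem{cor}{Corollary}[section]
\newtheorem{defi}{Definition}[section]
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\I}{\mathbb{I}}
\DeclareMathOperator{\Int}{int}
\DeclareMathOperator{\ind}{ind}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\diam}{diam}

\begin{document}

\title[On the density of topologically stable homeomorphisms]{On the density of topologically stable homeomorphisms of topological manifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that the topologically stable homeomorphisms are dense in the homeomorphism group of every closed topological manifold. This extends the density theorem of Shub from limits of diffeomorphisms to arbitrary homeomorphisms, and it covers the $4$-manifolds without handle decompositions. The approximating homeomorphisms are subshifts of finite type on their chain recurrent sets. In particular, homeomorphisms of finite entropy are dense in every dimension.
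\end{abstract}

\maketitle

\section{Introduction}

A basic question about any notion of stability is whether every system can be approximated by stable ones. For diffeomorphisms, Smale \cite{Sm} found a structurally stable map in each isotopy class, and Shub \cite{Sh} showed that such maps are $C^0$-dense (see also \cite{SS}). For homeomorphisms, the natural notion is the topological stability of Walters \cite{W}, and its density has been known where smooth approximation is available. In this paper, we prove the density on all closed topological manifolds.

We first fix the terminology. Throughout, $M$ is a closed topological manifold of dimension $n\ge1$ with a metric $d$, and $\mathcal{H}(M)$ is its homeomorphism group with the uniform distance $d_{C^0}$. A map $g\in\mathcal{H}(M)$ is {\em topologically stable} if for each $\epsilon>0$, every $g'\in\mathcal{H}(M)$ close enough to $g$ admits a continuous map $h:M\to M$ with $h\circ g'=g\circ h$ and $d_{C^0}(h,id)<\epsilon$. We write $CR(g)$ for the chain recurrent set of $g$.

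The diffeomorphisms constructed by Shub are topologically stable by a theorem of Nitecki \cite{N}. So, if $M$ is smooth, every uniform limit of diffeomorphisms is a limit of topologically stable maps. When $n\le3$, this accounts for all of $\mathcal{H}(M)$ \cite{Mun}. When $n\ge5$, it accounts exactly for the isotopy classes containing a diffeomorphism, and smooth approximation also fails when $n=4$ (see \cite{Mu}). On a non-smoothable manifold, it does not provide even one topologically stable homeomorphism. This is a familiar obstacle in $C^0$ dynamics. For instance, the proof of the $C^0$ general density theorem in \cite{CMN} turned out to cover only the limits of diffeomorphisms (see \cite{H2}). Likewise, the genericity of shadowing was obtained in \cite{O} for $n\le3$, and its extensions \cite{PP, GL} use other methods, which do not yield topological stability. As far as we know, the density problem has remained open in each dimension $n\ge4$. Our main result settles it.

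\begin{thm}
For every closed topological manifold $M$, the topologically stable homeomorphisms are dense in $\mathcal{H}(M)$.
\end{thm}

The approximating maps belong to the following class.

\begin{defi}
We call $g\in\mathcal{H}(M)$ an affine Smale homeomorphism if $g|_{CR(g)}$ is topologically conjugate to a subshift of finite type, and there are $\lambda\in(0,1)$ and finitely many disjoint open sets $O_j$, with charts $(u,s):O_j\to\R^{k_j}\times\R^{n-k_j}$, whose union $O$ contains $CR(g)$ and which have the following properties.
\begin{itemize}
\item[(S1)] Near each point of $O\cap g^{-1}(O)$, the map $g$ has the form $(u,s)\mapsto(p(u),q(s))$, where $p$ and $q$ are invertible affine maps, and $p^{-1}$ and $q$ are $\lambda$-Lipschitz.
\item[(S2)] $d(g^t(x),g^t(y))\to0$ as $t\to+\infty$, uniformly over all pairs $x,y$ which lie in the same $O_j$ and satisfy $u(x)=u(y)$.
\end{itemize}
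\end{defi}

Note that (S2) also concerns the orbits which leave $O$. It takes the place of strong transversality, and it is a weak form of the compatibility of the tubular families of Palis and Smale \cite{PS}. Theorem 1.1 is the combination of the next two theorems.

\begin{thm}
Every affine Smale homeomorphism is topologically stable.
\end{thm}

\begin{thm}
The affine Smale homeomorphisms are dense in $\mathcal{H}(M)$.
\end{thm}

Since $\mathcal{H}(M)$ is locally contractible \cite{EK}, we obtain a topological counterpart of the theorem of Smale.

\begin{cor}
Every $f\in\mathcal{H}(M)$ is joined to a topologically stable homeomorphism by an arbitrarily small isotopy.
\end{cor}

The topological entropy and the periodic points are carried by the chain recurrent set. A subshift of finite type has finite entropy, and its zeta function is rational \cite{BL}. Hence Theorem 1.3 also gives the following.

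\begin{cor}
The homeomorphisms with finite topological entropy and rational Artin--Mazur zeta function are dense in $\mathcal{H}(M)$.
\end{cor}

For $n\ne4$, the part about entropy follows from the Lipschitz approximation theorem of Sullivan \cite{Su}. That theorem is false for $n=4$ \cite{DS}, and there the conclusion appears to be new.

A dense class of maps also restricts the dynamics of every stable map, through surjective semiconjugacies. This type of argument was used by Hurley \cite{H1} on smooth manifolds and by Kawaguchi \cite{Ka} on Cantor spaces. It shows that `dense' cannot be replaced by `residual' in Theorem 1.1 (see \cite{O} for $n\le3$).

\begin{cor}
Every topologically stable $f\in\mathcal{H}(M)$ has finite topological entropy. If $n\ge2$, such maps form a meager subset of $\mathcal{H}(M)$.
\end{cor}

\begin{proof}
A continuous map close to the identity is homotopic to it, so it has degree one modulo $2$ on each component and is surjective. Thus $f$ is a factor of all nearby homeomorphisms, and Corollary 1.2 applies. For $n\ge2$, a generic homeomorphism has infinite entropy \cite{Y}.
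\end{proof}

Let us comment on the proof of Theorem 1.3. From \cite{Sm, Sh, SS} we take the idea of making the core of a handle transverse and then squeezing the handle toward its core. The transversality is supplied by the theorem of Kirby--Siebenmann, Marin, and Quinn (see \cite{Q2}). However, a non-smoothable $4$-manifold has no handle decomposition \cite{FQ}. We therefore use unrelated cubical tilings of finitely many charts, and let an orbit pass through these tilings one after another. The difficulty is to close up this process periodically. We do so in a second pass through the charts, which leaves the relevant part of the first pass unchanged.

The rest of the paper is arranged as follows. Section 2 collects the tools and states the main geometric step, Proposition 2.1. Theorem 1.2 is proved in Section 3, Proposition 2.1 in Section 4, and Theorem 1.3 in Section 5.

\section{Preliminaries}

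We put $\I=[-1,1]$. `Near a set' means `on a neighborhood of the set'. Manifolds have no boundary. From now on, isotopies are ambient, start at the identity, and have compact support. A map from a manifold to $\R^j$ is a {\em submersion} if near each point it consists of $j$ coordinates of a topological chart.

\subsection{{\it Chains}}

A sequence $(\xi_t)$ with $d(g(\xi_t),\xi_{t+1})\le\delta$ for all $t$ is a {\em $\delta$-chain} of $g$. A finite $\delta$-chain of positive length with equal endpoints is a {\em $\delta$-cycle}, and $CR(g)$ consists of the points lying on $\delta$-cycles for all $\delta>0$. Recall that $CR(g|_{CR(g)})=CR(g)$ \cite[Theorem 3.1.6]{AH}.

\begin{lem}
For every neighborhood $K$ of $CR(g)$, there are $\delta>0$ and $L$ such that each $\delta$-chain has at most $L$ terms outside $K$.
\end{lem}

\begin{proof}
By compactness, for small $\delta$ no $2\delta$-cycle meets $M\setminus\Int K$. Any two terms of a $\delta$-chain outside $K$ are then more than $\delta$ apart.
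\end{proof}

\begin{lem}
Fix $\lambda\in(0,1)$, $L\ge0$, and a nondecreasing function $\omega$ with $\omega(a)\ge a$ and $\lim_{a\to0}\omega(a)=0$. Consider the sequences $a_0,\dots,a_T\ge0$ which satisfy $a_{i+1}\le\lambda a_i+\delta$ for all but at most $L$ values of $i$, and $a_{i+1}\le\omega(a_i+\delta)$ for the remaining ones. Uniformly over these sequences, the following holds.
\begin{itemize}
\item[(1)] $\max_ia_i\to0$ as $a_0,\delta\to0$.
\item[(2)] If $\delta=0$ and all terms are at most a given constant, then $a_T\to0$ as $T\to\infty$.
\end{itemize}
\end{lem}

\begin{proof}
The steps of the first kind form at most $L+1$ runs. A run increases the value by at most $\delta/(1-\lambda)$, which gives (1). Some run has length at least $(T-L)/(L+1)$, which gives (2).
\end{proof}

\subsection{{\it Topological manifolds}}

We use the following known results, valid in all dimensions. The letter $\Delta$ denotes an open ball about $0\in\R^j$, which we shrink freely.

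Let $X$ be a manifold, and let $\Sigma$ be a locally flat hypersurface which is a closed subset of $X\times\Delta$. We say that $\Sigma$ is {\em transverse near} a compact set $C$ if, after shrinking $\Delta$, there are a neighborhood $U$ of $C\cap X$ in $X=X\times\{0\}$ and a locally flat hypersurface $Z\subset U$, possibly empty, with $\Sigma\cap(U\times\Delta)=Z\times\Delta$.

\begin{itemize}
\item[(T)] {\em Transversality} (\cite{Q2}, \cite[Section 9.5]{FQ}). Let $C,D\subset X\times\Delta$ be compact, let $V$ be a neighborhood of $D$, and let $\Sigma$ be transverse near $C$. Then an arbitrarily small isotopy supported in $V\setminus C$ makes $\Sigma$ transverse near $C\cup D$.
\end{itemize}

The smallness follows from the control of supports: cover $D$ by $\dim(X\times\Delta)+1$ sets, each a finite disjoint union of very small compact sets, and treat them in turn. We also note that the local flatness of $Z$ is automatic once $Z$ is a manifold, because $Z$ is then $1$-LCC in $U$ (see \cite{Bi}, \cite[Section 7.6]{DV}, \cite[Section 9.3]{FQ}).

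A {\em product chart} for a submersion $\pi:W\to\R^j$, about an open subset $U$ of $\pi^{-1}(0)$, is an open embedding $\Phi:U\times\Delta\to W$ with $\Phi(x,0)=x$ and $\pi(\Phi(x,v))=v$.

\begin{itemize}
\item[(U)] {\em Union lemma} (\cite[Section 6]{Si}). Let $E\subset K$ be compact subsets of $\pi^{-1}(0)$, where $E$ may be empty. Given a product chart about a neighborhood of $E$, there is one about a neighborhood of $K$ which agrees with it near $E\times\{0\}$.
\item[(B)] {\em Bicollars} (\cite{Br}, \cite[Essay I, Appendix A]{KS}). A two-sided locally flat hypersurface $\Sigma$ has a bicollar. Let $\gamma_0,\gamma_1$ be bicollars with the same positive side, defined near a compact set $D\cup E\subset\Sigma$, where $D,E$ are compact, and suppose that they agree near $E\times\{0\}$. For any neighborhood $V$ of $D$, there is an isotopy $k_t$, supported in $V\setminus E$ and fixing $\Sigma$ pointwise, with $k_1\circ\gamma_0=\gamma_1$ near $D\times\{0\}$.
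\end{itemize}

\begin{lem}
Let $X$ be a finite disjoint union of copies of $\I^l\subset\R^l$, $l\ge1$. Let $j_v:X\to\Int\I^l$, $v\in\I^k$, be embeddings which extend to a continuous family of open embeddings of a neighborhood of $X$. Then there is a continuous family of homeomorphisms $h_v$ of $\R^l$, supported in a fixed compact subset of $\Int\I^l$, such that $h_v\circ j_v$ does not depend on $v$ and is a similarity of ratio at most $1/2$ on each cube.
\end{lem}

\begin{proof}
The isotopy extension theorem with parameters in a cube (\cite{EK}, \cite[Section 6]{Si}) reduces the claim to a single embedding $j$. By the stable homeomorphism theorem \cite{Ki, Q1}, after composing $j$ with a homeomorphism supported near the images of the centers, we may assume that $j$ is an isometry near each center. Let $\sigma$ be supported near $X$ and equal to $x\mapsto tx$ on each cube, with $t>0$ small. Then $j\circ\sigma\circ j^{-1}$, extended by the identity, is as required.
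\end{proof}

For a homeomorphism $h$ of $\R^l$ supported in $\Int\I^l$, we denote the Alexander isotopy by $h^{[t]}(x)=th(x/t)$, $0<t\le1$, and $h^{[0]}=id$.

\subsection{{\it Boxes and stacks}}

A {\em box} of {\em index} $k=\ind B$ is a set $B=\iota_B(\I^k\times\I^{n-k})$ together with an open embedding $\iota_B:\R^k\times\R^{n-k}\to M$. Only the germ of $\iota_B$ along the cube will matter. We write $(u_B,s_B)=\iota_B^{-1}$. The {\em leaves} of $B$ are the sets $\iota_B(\{u\}\times\I^{n-k})$, $u\in\I^k$, and its {\em core} is $\iota_B(\I^k\times\{0\})$. We put
\[
\partial^uB=\iota_B(\partial\I^k\times\I^{n-k}),\qquad\partial^sB=\iota_B(\I^k\times\partial\I^{n-k}).
\]
For a homeomorphism $\phi$, the box $\phi(B)$ is given by $\phi\circ\iota_B$.

A map $\pi$ with values in $\R^j$ is {\em subordinate to $B$ at $z$} if $\pi=p\circ u_B$ near $z$ for some submersion $p$. This is an open condition on $z$. It is vacuous for $j=0$, and it implies $j\le\ind B$. It is also transitive: if $\pi$ is subordinate to $B'$ and $u_{B'}$ is subordinate to $B$ at $z$, then $\pi$ is subordinate to $B$ at $z$.

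A {\em stack} is a finite sequence of {\em layers}, each a finite family of disjoint boxes, with the following property. If a leaf $\ell$ of a box $B$ meets a box of a later layer, then $\ell$ is contained in a box $B'$ of a later layer such that $u_{B'}$ is subordinate to $B$ at every point of $\ell$. Homeomorphisms take stacks to stacks.

\subsection{{\it Tilings}}

Fix an open subset of $M$ identified with $\R^n$, with coordinates $x_1,\dots,x_n$, and write $x_I=(x_i)_{i\in I}$. Let $\eta$ be the reciprocal of a large even integer. For $a\in\Z$, we call the interval $[(a-\frac12)\eta,(a+\frac12)\eta]$ {\em even} or {\em odd} according to the parity of $a$. A {\em tile} $T$ is a product of $n$ such intervals, and its {\em type} is the set $I$ of positions of the even factors. We regard $T$ as a box of index $|I|$, where $u_T$ is $x_I$ and $s_T$ consists of the other coordinates, translated and rescaled. Distinct tiles of the same type are disjoint. Comparing the factors, we also see the following.
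\begin{itemize}
\item[(P1)] If $T'\ne T$ and $\ind T'\le\ind T$, then $T\cap T'\subset\partial^uT$. Each point of $\partial^uT$ lies in a tile of smaller index.
\item[(P2)] If $T'\ne T$ and $\ind T'\ge\ind T$, then $T\cap T'\subset\partial^sT$. Each point of $\partial^sT$ lies in a tile of larger index.
\end{itemize}

Put $K(r)=[-r,r]^n$. For an integer $r\ge1$, put $P(r)=K(r+\eta/2)$, and let $\mathcal{T}(r)$ be the family of tiles contained in $P(r)$. The outermost intervals of $P(r)$ are even. For $z\in\R^n$, let $I(z)$ be the set of $i$ such that $z_i$ lies in an even interval. We say that a box $B$ {\em fits the tiling on} a set $Z\subset\R^n$ if $x_{I(z)}$ is subordinate to $B$ at every $z\in B\cap Z$. A stack fits if all its boxes do. Note that $B$ fits on $P(r)$ if and only if, for every $T\in\mathcal{T}(r)$, the map $u_T$ is subordinate to $B$ at each point of $B\cap T$.

We divide $\mathcal{T}(r)$ into $2^n$ layers according to the type, ordered so that the index does not increase.

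\begin{lem}
\begin{itemize}
\item[(1)] If $B$ fits the tiling on $P(r)$, then every leaf of $B$ which meets $T\in\mathcal{T}(r)$ is contained in a leaf of $T$.
\item[(2)] If a stack, possibly empty, fits the tiling on $P(r)$, then appending the layers of $\mathcal{T}(r)$ to it gives a stack.
\end{itemize}
\end{lem}

\begin{proof}
(1) Let $\ell,\ell'$ be leaves of $B,T$, and let $z\in\ell\cap\ell'$. For $i\in I(z)$, the function $x_i$ is constant on $\ell$ near $z$. For the other $i$, the number $z_i$ is interior to an odd interval. So $\ell\cap\ell'$ is open and closed in the connected set $\ell$.

(2) By (1), it is enough to consider a leaf $\ell$ of a tile $T$ which meets a tile $T'$ of a later layer. Take $i$ in the type of $T$ but not in that of $T'$. On $\ell$, the function $x_i$ equals the common endpoint of the $i$-th factors of $T$ and $T'$. Replacing the $i$-th factor of $T$ by that of $T'$, we obtain the required tile.
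\end{proof}

We can now state the main geometric step.

\begin{prop}
Fix a chart as above, integers $r,L\ge1$, compact sets $C,C'\subset M$ with $C\subset\Int C'$, possibly empty, and $\epsilon>0$. Then there is $\delta>0$ with the following property. Let $\eta<\delta$, and let $\mathcal{B}$ be a stack with at most $L$ layers, whose boxes have diameter less than $\delta$, and which fits the tiling on $C'\cap P(r+1)$. Then there is $\phi\in\mathcal{H}(M)$ such that $d_{C^0}(\phi,id)<\epsilon$, $\phi=id$ on $C$, and $\phi(\mathcal{B})$ fits the tiling on $P(r)$.
\end{prop}

\section{Proof of Theorem 1.2}

We follow the classical scheme for shadowing, in which the unstable coordinates are corrected backward in time and the stable ones forward in time. The point to check is that the result depends continuously on the chain, even when the chain leaves $O$.

\begin{proof}[Proof of Theorem 1.2]
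Let $g$ be as in Definition 1.1. Let $\mathcal{P}_\delta\subset M^\Z$ be the space of bi-infinite $\delta$-chains of $g$, with the shift map $\sigma$. Given $\epsilon>0$, we shall find $\delta>0$ and a continuous map $\Psi:\mathcal{P}_\delta\to M$ such that
\begin{equation}
\Psi\circ\sigma=g\circ\Psi\quad\text{and}\quad d(\Psi(\xi),\xi_0)<\epsilon.
\end{equation}
This suffices: if $d_{C^0}(g,g')\le\delta$, then $h(x)=\Psi((g'^t(x))_{t\in\Z})$ is the required semiconjugacy.

Write $x\sim y$ if $x=y$, or if $x,y$ lie in the same $O_j$ and $u(x)=u(y)$. Take a compact neighborhood $K\subset O$ of $CR(g)$ and a continuous function $\chi:M\to[0,1]$, supported in $O$ and equal to $1$ on $K$. For sufficiently close points $x,y$, let $b(x,y)=y$ if $x\notin\supp\chi$, and otherwise let $b(x,y)$ be the point with coordinates
\[
\bigl(u(y),\ \chi(x)s(x)+(1-\chi(x))s(y)\bigr).
\]
Then $b$ is continuous, $b(x,x)=x$, and $b(x,y)\sim y$.

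For $\xi\in\mathcal{P}_\delta$, call the step from $t$ to $t+1$ {\em regular} if $\xi_t,\xi_{t+1}\in K$. By Lemma 2.1, there are at most $L$ other steps, where $L$ is independent of $\xi$ and of small $\delta$. By (S1) and compactness, at a regular step $g$ is given by a single formula $(p_t,q_t)$ on a ball of uniform radius about $\xi_t$. Let $\delta'\ge\delta$ bound the distance in coordinates between $g(\xi_t)$ and $\xi_{t+1}$ at the regular steps, with $\delta'\to0$ as $\delta\to0$.

First, for $T\in\Z$, define
\[
z^T_T=\xi_T,\qquad z^T_t=b(\xi_t,g^{-1}(z^T_{t+1}))\quad(t<T).
\]
As long as these points are close to the chain, at a regular step we have
\begin{equation}
u(z^T_t)=p_t^{-1}(u(z^T_{t+1})),\quad s(z^T_t)=s(\xi_t),\quad s(z^T_{t+1})=s(\xi_{t+1}).
\end{equation}
Let us measure distances at time $t$ in coordinates if $\xi_t\in K$, and by $d$ otherwise. The distance $a_t$ from $z^T_t$ to $\xi_t$ satisfies $a_t\le\lambda a_{t+1}+\delta'$ at a regular step. At any other step, uniform continuity gives $a_t\le\omega(a_{t+1}+\delta')$ for a fixed $\omega$ as in Lemma 2.2. By Lemma 2.2 (1), the recursion is well defined for small $\delta$, and $d(z^T_t,\xi_t)\to0$ uniformly as $\delta\to0$.

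The distance between $z^T_t$ and $z^{T'}_t$ satisfies the same inequalities with $0$ in place of $\delta'$. By Lemma 2.2 (2), the limit $z_t(\xi)=\lim_{T\to\infty}z^T_t$ exists uniformly in $\xi$. It is continuous in $\xi$, and $z_t(\sigma\xi)=z_{t+1}(\xi)$. Moreover, $z_t\sim g^{-1}(z_{t+1})$ at every step, and (3.2) holds for $(z_t)$ at the regular steps.

Next, consider a run of regular steps from $t_1$ to $t_2$, and put $w_t=g^{t-t_1}(z_{t_1})$. By induction and (3.2), for $t_1\le t\le t_2$ we have
\[
u(w_t)=u(z_t)\quad\text{and}\quad|s(w_t)-s(z_t)|\le\delta'/(1-\lambda).
\]
Thus the pairs $(w_{t_2},z_{t_2})$, as well as the pairs $(z_t,g^{-1}(z_{t+1}))$, are related by $\sim$ and are at distance at most $\delta''$, where $\delta''\to0$ as $\delta\to0$. Put
\[
\alpha(t)=\sup\{d(g^i(x),g^i(y)):i\ge t,\ x\sim y,\ d(x,y)\le\delta''\}.
\]
By (S2), $\alpha(t)\to0$ as $t\to\infty$. By (S2) and uniform continuity, $\alpha(0)\to0$ as $\delta\to0$. Any time interval splits into at most $2L+1$ blocks, each a run of regular steps or a single step. Summing over the blocks, we get
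\[
d(g^a(z_{-a}),g^{c}(z_{-c}))\le(2L+1)\,\alpha(c)\qquad(a\ge c\ge0).
\]
Hence $\Psi(\xi)=\lim_{a\to\infty}g^a(z_{-a}(\xi))$ exists uniformly, is continuous, and is within $(2L+1)\alpha(0)$ of $z_0(\xi)$. It satisfies (3.1) for small $\delta$.
\end{proof}

\section{Proof of Proposition 2.1}

We need to make transverse not only the core of a box but all its nearby parallel copies, and in the same way. The next lemma does this one normal direction at a time.

Let $\Sigma$ be a manifold, identified with $\Sigma\times\{0\}\subset\Sigma\times\R^l$, and let $A\subset\Sigma$ be closed. Let $\pi:W\to\R^j$ be a submersion on an open set $W\subset\Sigma\times\R^l$. A point of $\Sigma\cap W$ is {\em good} for $\pi$ if $\pi(y,\tau)=p(y)$ near it, for some submersion $p$. Let $\mathrm{Bad}(\pi)$ be the set of points of $A\cap\pi^{-1}(0)$ which are not good. It is closed in $W$.

\begin{lem}
If $\mathrm{Bad}(\pi)$ is compact, there is an isotopy $\phi_t$ of $W$ with $\mathrm{Bad}(\pi\circ\phi_1)=\emptyset$.
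\end{lem}

\begin{proof}
The case $l=0$ is trivial. Suppose that $l=1$, and put $X=\pi^{-1}(0)$. Take compact sets $K_1,K_2,K_3\subset W$ with $\mathrm{Bad}(\pi)\subset\Int K_1$ and $K_i\subset\Int K_{i+1}$. The compact set
\[
E=(A\cap X\cap K_3)\setminus\Int K_1
\]
consists of good points. By (U), the submersion $\pi|_\Sigma$, considered near $E$, has a product chart $c$ about a neighborhood of $E$. Then $((z,\tau),v)\mapsto(c(z,v),\tau)$ restricts to a product chart for $\pi$ about a neighborhood of $E$ in $X$. By (U) again, there is a product chart about a neighborhood $X_0$ of $X\cap K_3$ which agrees with this one near $E$. We identify its image with $X_0\times\Delta$. In this product, $\Sigma$ is transverse near some compact neighborhood $C$ of $E$.

By (T), there is an isotopy $h_t$, supported in $\Int K_3\setminus C$, such that $h_1(\Sigma)$ is transverse near $C\cup(X\cap K_2)$. The compact set $(X\cap K_3)\setminus(\Int K_2\cup\Int C)$ is disjoint from $A$. So, taking $h_t$ small enough, we have
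\begin{equation}
h_1(A)\cap X\cap K_3=D\cup E,\quad\text{where }D=h_1(A)\cap X\cap K_2.
\end{equation}
Near $D\cup E$, we have $h_1(\Sigma)=Z\times\Delta$ for a locally flat hypersurface $Z$ of an open subset of $X_0$. The two sides of $h_1(\Sigma)$ determine two sides of $Z$. By (B), $Z$ has a bicollar $\beta$ which respects the sides and satisfies $\beta(z,\tau)=(z,\tau)$ near $E$. Now $h_1(\Sigma)$ has two bicollars near $D\cup E$, namely
\[
\gamma_0(y,\tau)=h_1(h_1^{-1}(y),\tau)\quad\text{and}\quad\gamma_1((z,v),\tau)=(\beta(z,\tau),v).
\]
They agree near $E$, and $\pi\circ\gamma_1$ does not depend on $\tau$. Take $k_t$ as in (B), supported in $\Int K_3\setminus E$, and put $\phi_t=k_t\circ h_t$. Near $h_1^{-1}(D)$, we have $\pi(\phi_1(y,\tau))=\pi(h_1(y))$, and the right side is a submersion in $y$. By (4.1), the other zeros of $\pi\circ\phi_1$ in $A$ lie in $E$ or outside $K_3$. Near such points $\phi_1$ is the identity, so they remain good.

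For $l>1$, we use induction. Write $\Sigma\times\R^l=\Sigma'\times\R$ with $\Sigma'=\Sigma\times\R^{l-1}$. A point which is good with respect to $\Sigma$ is good with respect to $\Sigma'$. So the case $l=1$ applies to $\Sigma'$ and $A$, and gives an isotopy $\phi'_t$. Put $\pi'=\pi\circ\phi'_1$, and let $W'\subset\Sigma'$ be the open set of points which are good for $\pi'$ with respect to $\Sigma'$. It contains $A\cap\pi'^{-1}(0)$, and $\pi'|_{W'}$ is a submersion. With respect to $\Sigma$, the set $\mathrm{Bad}(\pi'|_{W'})$ is a closed subset of the compact set
\[
A\cap\pi'^{-1}(0)\cap(\mathrm{Bad}(\pi)\cup\supp\phi'_1).
\]
The induction hypothesis gives an isotopy $\psi_t$ of $W'$ which removes it. Extend $\psi_t$ to $W$ by $\tilde\psi_t(y,\tau)=(\psi_{t\mu(\tau)}(y),\tau)$, where $\mu:\R\to[0,1]$ has small support and equals $1$ near $0$. Then $\phi_t=\phi'_t\circ\tilde\psi_t$ is as required.
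\end{proof}

We return to the chart $\R^n\subset M$. For $z\in\R^n$, put $I_0(z)=\{i:z_i\in2\eta\Z\}$, which is a subset of $I(z)$. We say that a box $B$ is {\em transverse to the grid at $z$} if $x_{I_0(z)}$ is subordinate to $B$ at $z$. This is an open condition on $z$, because $I_0(z')\subset I_0(z)$ for $z'$ near $z$.

\begin{lem}
Let $B\subset\R^n$ be a box, $V$ an open neighborhood of $B$, and $Y$ a closed set. Suppose that $B\cap Y$ is a union of leaves, and that $B$ is transverse to the grid at its points in $Y$. Then there is a homeomorphism $\phi$, compactly supported in $V\setminus Y$, such that $\phi(B)$ is transverse to the grid at all of its points.
\end{lem}

\begin{proof}
Let $k=\ind B$. We first treat the core. Suppose that transversality holds at the points $z$ of the core with $|I_0(z)|>j$, as it does for $j=n$. The points of the core with $|I_0(z)|=j$ at which it fails form finitely many disjoint compact sets. Each of them misses $Y$ and lies in one affine subspace $\{x_I=c\}$, with $|I|=j$ and $c\in(2\eta\Z)^I$. Choose disjoint open neighborhoods $W\subset V\setminus Y$ of these sets, each meeting no grid hyperplane other than the $j$ given ones. In each $W$, apply Lemma 4.1 in the coordinates of $B$, with $\Sigma=\R^k$, $A=\I^k$, and $\pi=x_I-c$. This gives transversality at the points of the core with $|I_0(z)|\ge j$. By descending induction, we may assume that it holds along the whole core.

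Put $A_0=u_B(B\cap Y)$. By openness and compactness, there are an open neighborhood $A_1$ of $A_0$ and $\rho\in(0,1)$ such that $B$ is transverse at $\iota_B(u,s)\in B$ whenever $u\in A_1$ or $s\in\rho\I^{n-k}$. Take a continuous function $\mu:\R^k\to[\rho,1]$ which equals $\rho$ on $\I^k\setminus A_1$, and equals $1$ outside a small neighborhood of this set. The map $(u,s)\mapsto(u,\mu(u)s)$ on $\R^k\times\I^{n-k}$ extends radially in $s$ to a homeomorphism which preserves $u$ and is supported near $(\I^k\setminus A_1)\times\I^{n-k}$. Transported by $\iota_B$, it is supported in $V\setminus Y$. It does not change $u_B$, and it moves $B$ into the set where transversality holds.
\end{proof}

\begin{proof}[Proof of Proposition 2.1]
Take a compact set $C''$ with $C\subset\Int C''$ and $C''\subset\Int C'$. Take a compactly supported continuous function $\chi:\R^n\to[0,1]$, equal to $0$ near $C$ and to $1$ near $K(r+1)\setminus\Int C''$. These choices do not depend on $\delta$, which is assumed to be small in what follows.

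{\em Step 1: transversality to the grid.} Select the boxes which meet $K(r+\frac12)$. Going through the layers in order, also select every box which meets a selected box of an earlier layer. The selected boxes form a stack and lie within $L\delta$ of $K(r+\frac12)$.

We make the selected boxes transverse to the grid, from the last layer to the first. Each move is applied to the whole of $\mathcal{B}$. Suppose that the later layers have been treated, and let $Y$ be the union of their selected boxes. Let $B$ be a selected box of the current layer. By the definition of a stack and the transitivity of subordination, $B$ and $Y$ satisfy the hypotheses of Lemma 4.2. We apply this lemma, in small disjoint neighborhoods of the boxes of the layer, to those $B$ which are not yet transverse everywhere. The later layers are not disturbed.

If all diameters are less than $\delta_1$ before a layer is treated, then the move displaces points by less than $\delta_1$, and all diameters are less than $3\delta_1$ afterward. So the composition $\phi'$ of the moves satisfies $d_{C^0}(\phi',id)<3^L\delta$, and the selected boxes stay in $K(r+1)$. A selected box which lies in $C'$ and misses the supports of the previous moves is already transverse. Therefore $\phi'$ is supported within $3^L\delta$ of $M\setminus C'$. In particular, $\phi'=id$ near $C''$.

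By compactness, there is now $\rho\in(0,\eta/2)$ with the following property.
\begin{itemize}
\item[($*$)] If $z$ lies in a selected box $B$ of $\phi'(\mathcal{B})$ and $I=\{i:\operatorname{dist}(z_i,2\eta\Z)\le\rho\}$, then $x_I$ is subordinate to $B$ at $z$.
\end{itemize}

{\em Step 2: expansion.} Let $\theta$ be the odd homeomorphism of $\R$ which commutes with the translation by $2\eta$, and which maps $[0,\rho]$ and $[\rho,\eta]$ affinely and increasingly onto $[0,\eta/2]$ and $[\eta/2,\eta]$. Put $\theta_t=(1-t)id+t\theta$. If $\theta_t(x)$ lies in an even interval, then $x$ lies in the same interval. Let $\kappa:\R\to\R$ be continuous and constant near each odd interval, with $|\kappa(x)-x|\le\eta$. For $1\le i\le n$, let $\Theta_i$ be the map which changes only $x_i$, replacing it by
\[
\theta_{\chi(y)}(x_i),\quad\text{where $y_j=\kappa(x_j)$ for $j\ne i$, and $y_i$ is a point of $2\eta\Z$ nearest to $x_i$}.
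\]
The number $y_i$ jumps only at points fixed by all $\theta_t$. Hence $\Theta_i$ is continuous, and it is an increasing bijection on each line in the $i$-th direction. It is thus a compactly supported homeomorphism, which changes $x_i$ by less than $\eta$.

We claim that if a box $B$ fits the tiling at $z\in B$, then $\Theta_i(B)$ fits at $w=\Theta_i(z)$. If $i\notin I(w)$, then $I(w)\subset I(z)$ and $x_{I(w)}\circ\Theta_i=x_{I(w)}$, so the claim is clear. If $i\in I(w)$, then $I(w)=I(z)$; call this set $I$. Near $z$, the number $y_i$ is constant, and so is $y_j$ for $j\notin I$. Therefore $x_I\circ\Theta_i$ is a function of $x_I$ alone, and this function is a local homeomorphism. The claim follows.

Put $\Theta=\Theta_n\circ\dots\circ\Theta_1$ and $\phi=\Theta\circ\phi'$. For small $\delta$, we have $d_{C^0}(\phi,id)<\epsilon$ and $\phi=id$ on $C$. Let $z$ lie in a box $B$ of $\phi'(\mathcal{B})$, with $\Theta(z)\in P(r)$. As $\phi$ is close to the identity, $B$ is selected and $z\in K(r+1)$. If $z\in C''$, then $B$ fits at $z$ by hypothesis, and the claim applies. Otherwise, $\Theta=\theta\times\dots\times\theta$ near $z$, and ($*$) applies. In both cases, $\Theta(B)$ fits the tiling at $\Theta(z)$.
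\end{proof}

\section{Proof of Theorem 1.3}

Fix $f\in\mathcal{H}(M)$. Choose $N$ charts, each identified with $\R^n$, such that the interiors of their cubes $K_1(1),\dots,K_N(1)$ cover $M$. A subscript $m$ on $K$, $P$, or $\mathcal{T}$ refers to the $m$-th chart. We use the same $\eta$ in all charts. A quantity is called {\em negligible} if it tends to $0$ with $\eta$, and a map is called negligible if its distance from the identity is. We use Proposition 2.1 only $2N$ times, with $r,L,C,C'$ independent of $\eta$ and with boxes of negligible diameter. So we may take the resulting homeomorphisms to be negligible.

We shall construct a homeomorphism $F$ of $M\times\Z/N\Z$ which sends each {\em level} $M\times\{m\}$ to the next one. The approximation $g$ of $f$ will be $F^N$ on the level $N$.

\subsection*{\it 1. Construction of $F$}

Put $R=N+4$. In the first pass, we choose negligible homeomorphisms $\phi_1=id,\phi_2,\dots,\phi_N$. Writing $\Phi_{m,l}=\phi_m\circ\dots\circ\phi_{l+1}$ and $\Phi_{m,m}=id$, we require that
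\begin{equation}
\Phi_{m,l}(\mathcal{T}_l(R))\text{ fits the $m$-th tiling on }P_m(R)\qquad(1\le l<m).
\end{equation}
This is possible by induction. Indeed, by Lemma 2.4 (2), the families $\Phi_{m-1,l}(\mathcal{T}_l(R))$, $l=1,\dots,m-1$, form a stack in this order, and Proposition 2.1 with $C=C'=\emptyset$ gives $\phi_m$. By the same lemma, the families
\[
(f\circ\Phi_{N,l})(\mathcal{T}_l(2)),\qquad l=1,\dots,N,
\]
form a stack $\mathcal{B}$. It has at most $2^nN$ layers, and its boxes have negligible diameter.

In the second pass, we choose negligible homeomorphisms $\psi_1,\dots,\psi_N$. Writing $G_m=\psi_m\circ\phi_m$, $G_{m,l}=G_m\circ\dots\circ G_{l+1}$, and $G_{m,m}=id$, we require that
\begin{gather}
G_{m,0}(\mathcal{B})\text{ fits the $m$-th tiling on }P_m(R-1),\\
G_{m,l}=\Phi_{m,l}\text{ on }K_l(R-m-1)\qquad(1\le l\le m).
\end{gather}
Suppose that this has been done up to $m-1$, and put
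\[
C=\bigcup_{1\le l<m}K_l(R-m-\tfrac23),\qquad C'=\bigcup_{1\le l<m}K_l(R-m-\tfrac13).
\]
We check that the stack $(\phi_m\circ G_{m-1,0})(\mathcal{B})$ already fits the $m$-th tiling on $C'\cap P_m(R)$. Let $z$ be a point of this set in the image of $B\in\mathcal{B}$. For some $l<m$, the point $z'=\Phi_{m,l}^{-1}(z)$ lies in $\Int K_l(R-m)$, since $\Phi_{m,l}$ is negligible. By (5.3) for $m-1$, we have $\phi_m\circ G_{m-1,l}=\Phi_{m,l}$ near $z'$, and so $z'\in G_{l,0}(B)$. Take $T\in\mathcal{T}_l(R-1)$ containing $z'$. At $z'$, the map $u_T$ is subordinate to $G_{l,0}(B)$ by (5.2), and $x_{I(z)}\circ\Phi_{m,l}$ is subordinate to $T$ by (5.1). Transitivity gives the assertion.

Proposition 2.1 now gives $\psi_m$ satisfying (5.2) and equal to the identity on $C$. Since $\Phi_{m,l}(K_l(R-m-1))\subset C$ for $l<m$, we also get (5.3).

Define
\[
F(x,m)=(G_{m+1}(x),m+1)\quad(1\le m<N),\qquad F(x,N)=(G_1(f(x)),1).
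\]
From now on, a {\em tile} means a member of $\mathcal{T}_m(2)$ placed on the level $m$, for some $m$. It is {\em inner} if it belongs to $\mathcal{T}_m(1)$. All the neighbors of an inner tile are tiles, so (P1) and (P2) remain valid when $T$ is inner. A {\em round} is an orbit segment going once through the levels $1,\dots,N$. For small $\eta$, the following holds.
\begin{itemize}
\item[(F1)] Every round meets an inner tile.
\item[(F2)] If $A,B$ are tiles, $t>0$, and $z\in A\cap F^{-t}(B)$, then $u_B\circ F^t$ is subordinate to $A$ at $z$.
\end{itemize}
Indeed, (F1) holds because the $G_m$ are negligible and the sets $\Int K_m(1)$ cover $M$. For (F2), note that $G_{m,l}=\Phi_{m,l}$ on $K_l(3)$ by (5.3). So (F2) follows from (5.1) if the two visits are in the same round, and from (5.2) if they are in consecutive rounds. The general case follows from (F1) and transitivity.

\subsection*{\it 2. The graph of returns}

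Here we use only (F1) and (F2). By (F1), the first return time to the union of the inner tiles is at most $2N$. By (F2) and Lemma 2.4 (1), we have the following.
\begin{itemize}
\item[(F3)] If $\ell$ is a leaf of a tile $A$, $t>0$, and $F^t(\ell)$ meets a tile $B$, then $\ind B\le\ind A$, and $F^t(\ell)$ lies in a leaf of $B$.
\end{itemize}

Let $A,B$ be inner tiles of the same index $k$, and let $t>0$. Let $D(A,B,t)$ be the set of $u\in\I^k$ such that the leaf of $A$ over $u$ first returns to the inner tiles at time $t$, and then lies in $B$. By (F3), $u_B\circ F^t$ induces a map $p:D(A,B,t)\to\I^k$.

\begin{lem}
The set $D(A,B,t)$ is a compact subset of $\Int\I^k$, and $F^t$ sends the corresponding leaves into $B\setminus\partial^sB$. The set has finitely many components, and $p$ maps each of them homeomorphically onto $\I^k$.
\end{lem}

\begin{proof}
Let $D_0$ be the compact set of all $u$ whose leaf is mapped into $B$ by $F^t$. By (P1), (P2), and (F3), these leaves miss $\partial^uA$, and their images miss $\partial^sB$. By (F2), $p(u)=u_B(F^t(\iota_A(u,0)))$ is a local homeomorphism near $D_0$. Near $D_0$, we have $D_0=p^{-1}(\I^k)$. So $p:D_0\to\I^k$ is a finite covering, possibly empty, and hence is trivial.

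It remains to see that $D(A,B,t)$ is open and closed in $D_0$. Let $A'$ be an inner tile and $0<t'<t$. The set of $u\in D_0$ whose leaf is in $A'$ at time $t'$ is closed. If it is nonempty, then $\ind A'=k$ by (F3). The first paragraph, applied to $A,A'$ and to $A',B$, shows that such leaves pass through the interior of $A'$. So this set is also open.
\end{proof}

We regard each component $D_e$ of $D(A,B,t)$ as an {\em edge} $e$ from $A$ to $B$, of index $k$ and length $t_e=t$. This defines a finite graph. Put $p_e=p|_{D_e}$ and $R_e=\iota_A(D_e\times\I^{n-k})$. On $R_e$, in the coordinates of $A$ and $B$, the first return map has the form
\begin{equation}
F^{t_e}(u,s)=(p_e(u),\,q_{e,p_e(u)}(s)).
\end{equation}
The sets $R_e$ are pairwise disjoint. Indeed, by Lemma 5.1, a point of $R_e$ determines $A$ by (P1), and then determines $t$, and $B$ by (P2). Since the first return map is injective, the sets $F^{t_e}(R_e)$ are pairwise disjoint as well. By (F2) and compactness, formula (5.4) extends to a neighborhood of $R_e$, with $p_e$ and $q_{e,v}$ open embeddings. Hence Lemma 2.3 applies to the maps $p_e^{-1}$ of the edges leaving a given tile. It also applies to the families $q_{e,v}$, $v\in\I^k$, of the edges entering a given tile.

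\subsection*{\it 3. Straightening the returns}

We modify $F$ so that the following holds as well.
\begin{itemize}
\item[(F4)] For each edge $e$, the map $q_e=q_{e,v}$ does not depend on $v$, and $p_e^{-1}$ and $q_e$ are similarities of ratio at most $1/2$.
\end{itemize}

Call a homeomorphism $H$ {\em admissible} if it is supported in the union of the tiles, preserves each tile $T$, and $u_T\circ H$ is subordinate to $T$ at each point of $T$. Then $F\circ H$ and $H\circ F$ satisfy (F2). Indeed, from one visit to the tiles to the next, their iterates are locally $F^t\circ H$ and $H\circ F^t$, and subordination is transitive. Any composition of admissible maps is admissible and negligible. So these modifications also preserve (F1), for $\eta$ fixed small enough in advance. Below, $\beta(y)=\prod_i\beta_0(y_i)$, where $\beta_0:\R\to[0,1]$ is continuous, supported in $(-2,2)$, and equal to $1$ near $\I$.

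We first treat the maps $p_e$, for the indices $k=1,\dots,n$ in this order. Let $A$ be an inner tile of index $k$. Lemma 2.3 gives a homeomorphism $h$, supported in $\Int\I^k$, such that $(p_e\circ h)^{-1}$ is a similarity of ratio at most $1/2$ for each edge $e$ leaving $A$. In the coordinates of $A$, put
\[
H_A(u,s)=(h^{[\beta(s)]}(u),s).
\]
If a tile $T$ meets $\supp H_A$, then its type contains that of $A$, and near $T$ the function $\beta(s)$ depends only on $u_T$. So $H_A$ is admissible. Its support meets no tile of index at most $k$ other than $A$. Let $H$ be the composition of these $H_A$, in any order, and replace $F$ by $F\circ H$. By (F3), an orbit leaving an inner tile of index at most $k$ avoids $\supp H$ until its first return. So on such tiles the first return map is just precomposed with $H$. This straightens $p_e$ for the edges of index $k$, and does not change the edges of smaller index.

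We next treat the maps $q_{e,v}$, for $k=n-1,\dots,0$ in this order. Let $B$ be an inner tile of index $k$, and let $h_v$ be given by Lemma 2.3 for the edges entering $B$. Let $\varrho:\R^k\to\I^k$ be a retraction. In the coordinates of $B$, put
\[
H'_B(u,s)=(u,h_{\varrho(u)}^{[\beta(u)]}(s)).
\]
If a tile $T$ meets $\supp H'_B$, then its type is contained in that of $B$. So $H'_B$ is admissible, and it preserves every leaf of every tile. Its support meets no tile of index at least $k$ other than $B$. Let $H'$ be the composition of these $H'_B$, and replace $F$ by $H'\circ F$.

This replacement changes none of $t_e$, $D_e$, and $p_e$. To see this, write $z\approx z'$ if, at every time $t\ge0$, the points $F^t(z)$ and $F^t(z')$ lie in the same tiles and in the same leaves of these tiles. We have $H'(z)\approx z$ by (F3), and $F$ preserves $\approx$. Hence $(H'\circ F)^t(z)\approx F^t(z)$ for all $t\ge0$, as needed. Moreover, by (F3), an orbit following an edge of index at least $k$ avoids $\supp H'$ at the intermediate times. So its return is just postcomposed with $H'$. This straightens $q_{e,v}$ for the edges of index $k$, and does not change it for the edges of larger index. We have obtained (F4).

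\subsection*{\it 4. End of the proof}

Let $g$ be $F^N$ on the level $N$. It is a composition of $f$ with negligible maps, so $g\to f$ as $\eta\to0$. We show that $g$ is an affine Smale homeomorphism.

Let $\Lambda$ be the set of points whose full $F$-orbit meets inner tiles of only one index. Such an orbit follows a unique bi-infinite path in the graph. Conversely, by (F4), each bi-infinite path is followed by exactly one orbit, which depends continuously on the path. So $\Lambda$ is compact, and $F|_\Lambda$ is conjugate to the edge shift of the graph obtained by subdividing each $e$ into $t_e$ edges.

We claim that $CR(F)\subset\Lambda$. By (F1), (F3), and compactness, there is $\gamma>0$ such that the following holds for all small $\delta$. Every $\delta$-chain of length $2N$ comes within $\gamma$ of an inner tile, and no $\delta$-chain of length between $1$ and $2N+1$ leads from the $\gamma$-neighborhood of an inner tile to that of an inner tile of larger index. Thus, along a periodically repeated $\delta$-cycle, all the inner tiles approached within $\gamma$ have the same index. For small $\delta$, such a cycle through a given point follows any given finite part of the orbit of that point within $\gamma$. This proves the claim.

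Let $\Lambda_N$ be the part of $\Lambda$ on the level $N$. Then $g|_{\Lambda_N}$ is conjugate to an edge shift, and
\[
CR(g)=CR(g|_{CR(g)})\subset CR(g|_{\Lambda_N})\subset CR(g).
\]
The chain recurrent set of an edge shift is the edge shift of the union of the strongly connected components. So $g|_{CR(g)}$ is conjugate to a subshift of finite type.

Next, consider the open sets $F^i(\Int R_e)$, $0\le i<t_e$. They are disjoint, since $t_e$ is a first return time. By Lemma 5.1, applied to consecutive edges of a path, their union $\hat O$ contains $\Lambda$. Put $\lambda=2^{-1/(2N)}$. If $e$ leaves $A$, give $F^i(\Int R_e)$ the chart
\[
(u,s)=(\lambda^{-i}u_A,\ \lambda^is_A)\circ F^{-i}.
\]
For $i<t_e-1$, the map $F$ is $(u,s)\mapsto(\lambda^{-1}u,\lambda s)$ in these charts. For $i=t_e-1$, it is a product of affine maps by (F4), and the two Lipschitz constants in (S1) are at most $\lambda^{1-t_e}/2\le\lambda$. Let $O$ be the set of points $z$ of the level $N$ with $z,F(z),\dots,F^N(z)\in\hat O$, with the restricted charts. It contains $CR(g)$, and $g$ satisfies (S1) on it.

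Finally, two points as in (S2) lie in $F^i(\ell)$, for a leaf $\ell$ of an inner tile and some $0\le i<2N$. So it suffices to show that $\diam F^t(\ell)\to0$, uniformly in $\ell$. By (F1) and (F3), the images of $\ell$ lie in leaves of inner tiles at successive return times, with gaps at most $2N$. Choose such a tile at each return, and let $a_i$ be the diameter of the image at the $i$-th return, measured in the $s$-coordinate of that tile. The index drops at most $n$ times. Every other return follows an edge, and gives $a_{i+1}\le a_i/2$ by (F4). At a drop, we have $a_{i+1}\le\omega(a_i)$ for a fixed modulus of continuity $\omega$. By Lemma 2.2 (2), $a_i\to0$ uniformly, and the uniform continuity of $F$ takes care of the times between returns. This proves (S2), and completes the proof of Theorem 1.3. \qed

\end{document}
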